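\documentclass[11pt]{amsart}

\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\qi{{\mathbf i}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Exceptional fibers of Seifert surgeries on knots in solid tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every known Seifert fibered Dehn surgery on a knot in $S^3$ has at most four exceptional fibers, but no general bound has been proved. We solve the corresponding problem for knots in a solid torus: there are at most three exceptional fibers, and this is sharp. It follows that four is the sharp bound in $S^3$ for all surgeries with a seiferter and for all surgeries on non-hyperbolic knots. We also determine the multiplicities that occur when these bounds are attained.
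\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in a compact connected orientable $3$-manifold $M$, and let $\gamma$ be a slope on the boundary of a regular neighborhood $N(K)$. We write $M(K;\gamma)$ for the result of {\em $\gamma$-Dehn surgery} on $K$, and $K^*$ for the core of the new solid torus. When $M=S^3$ we shorten this to $K(\gamma)$.

A {\em Seifert surgery} is one that yields a Seifert fibered space. Following \cite{DMM}, a {\em seiferter} for a Seifert surgery $K(\gamma)$ is a knot $c$ in $S^3-K$ which is unknotted in $S^3$ and is a fiber of a Seifert fibration of $K(\gamma)$. Removing a neighborhood of $c$ gives a Seifert surgery on a knot in a solid torus. Miyazaki and Motegi \cite{MM2} conjectured that seiferters always exist, and they have been found in a wide range of examples. See \cite{DMM,MM2}.

Our concern is the number of exceptional fibers that a Seifert surgery can produce. As far as we know, no bound independent of the knot has been proved, either in $S^3$ or in the solid torus. The closest earlier results are these.

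(1) A Seifert surgery on a torus knot has at most three exceptional fibers \cite{Mo}. Kalliongis and Tsau \cite{KT} showed that four occur on the connected sum of two torus knots. See Section 4.

(2) Miyazaki and Motegi \cite{MM1} analyzed Seifert surgeries on satellite knots. In the toroidal case these arise from Seifert surgeries on knots in a solid torus, which they studied further in \cite{MM2}. See Section 5.

(3) The known Seifert surgeries on hyperbolic knots in $S^3$ fiber over $S^2$ with at most three exceptional fibers or over $P^2$ with at most two. See \cite[Section 3.3]{Go2} and \cite[Section 3]{Du}.

(4) Howie \cite{Ho} proved that a free product of three nontrivial cyclic groups is not the normal closure of one element. This bounds the number of summands of a reducible surgery on a knot in $S^3$. See Sections 2 and 6.

In this paper we settle the problem for the solid torus. The method is to kill both $K^*$ and a regular fiber in the fundamental group of the surgered manifold. The result is a one-relator quotient of a free product of cyclic groups, and it is also a quotient of $\Z$. We determine when such a quotient can be cyclic, by combining Howie's degree argument with a count of crossed homomorphisms in positive characteristic.

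\begin{theorem}\label{main1}
Let $K$ be a knot with winding number $\omega$ in a solid torus $V$. Any Seifert fibration of $V(K;\gamma)$ is either over the disk with at most three exceptional fibers or over the M\"obius band with at most one.

If there are three, their multiplicities can be labeled $p,q,r$ so that $\gcd(p,q)=1$ and $r$ divides $\omega$. Every triple $p,q,r\geq 2$ with $\gcd(p,q)=1$ occurs for some $K$ and $\gamma$.
\end{theorem}

\begin{theorem}\label{main2}
Let $K$ be a knot in $S^3$, and fix a Seifert fibration of $K(\gamma)$. Assume that some fiber is a seiferter, or that $K$ is not hyperbolic. Then the fibration is either over $S^2$ with at most four exceptional fibers or over $P^2$ with at most two.

If there are four, their multiplicities can be labeled $p,q,r,s$ so that $\gcd(p,q)=\gcd(r,s)=1$. Every such quadruple of integers $\geq 2$ occurs for a surgery with a seiferter on a non-hyperbolic knot.
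\end{theorem}

We obtain no bound for a surgery on a hyperbolic knot in $S^3$ that has no seiferter. We also do not decide whether a hyperbolic knot can give four exceptional fibers.

The rest of the paper runs as follows. Section 2 contains the group theory. Section 3 gives the upper bounds in a solid torus. Section 4 treats surgeries with a seiferter and describes the examples which attain the bounds; Theorem \ref{main1} follows from Theorem \ref{solid} and Lemma \ref{examples}. Section 5 treats non-hyperbolic knots; Theorem \ref{main2} follows from Theorems \ref{seif} and \ref{nonhyp} and Lemma \ref{examples}. Section 6 applies the same group theory to reducible surgeries on knots in lens spaces.

In what follows, Seifert fibrations have no degenerate fibers. We write $S(a_1,\ldots,a_n)$ for a Seifert fibered space with base surface $S$ whose exceptional fibers have multiplicities $a_1,\ldots,a_n\geq 2$. The distance between two slopes is denoted by $\Delta$, and normal closure by $\ncl{\ }$. We use the convention $\gcd(0,0)=0$.

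\section{Cyclic one-relator quotients}

In this section we find the free products of three or more cyclic groups that become cyclic after adding one relation.

Let $G=A_1*\cdots*A_n$ with $n\geq 3$, where each $A_j$ is a nontrivial cyclic group, finite or infinite, with generator $x_j$. Fix $w\in G$ and put $\Gamma=G/\ncl{w}$. Let $w_j$ be the image of $w$ under the projection $G\to A_j$. We say that $A_j$ {\em survives} if its image in $\Gamma$ is nontrivial.

\begin{theorem}\label{algebra}
If $\Gamma$ is cyclic (possibly trivial), then $n=3$. Moreover, after renumbering, $A_1$ and $A_2$ are finite groups of coprime orders and $A_3\to\Gamma$ is an isomorphism.
\end{theorem}

\begin{proof}
By Lemma \ref{count} below, at most one factor survives. Renumber so that $A_1,\ldots,A_{n-1}$ do not. The projection onto $A_j$ induces a surjection $\Gamma\to A_j/\langle w_j\rangle$, which takes $x_j$ to a generator. Hence $w_j$ generates $A_j$ for every $j<n$, and in particular $w_j\neq 1$ for these $j$.

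By Lemma \ref{degree} below, at most two of $w_1,\ldots,w_n$ are nontrivial. Thus $n=3$ and $w_3=1$. The map $A_3\to\Gamma$ is onto because the other factors do not survive. It is injective because the projection onto $A_3$ factors through $\Gamma$.

Finally, $(A_1\times A_2)/\langle(w_1,w_2)\rangle$ is a quotient of $\Gamma$ generated by $x_1$ and $x_2$, so it is trivial. Therefore $A_1\times A_2$ is cyclic, which means that $A_1$ and $A_2$ have finite coprime orders.
\end{proof}

The first lemma is the usual count of generators against relations in twisted cohomology. The point is to choose the characteristic so that a third factor contributes even if it does not survive.

\begin{lemma}\label{count}
If $\Gamma$ is cyclic, then at most one factor survives.
\end{lemma}

\begin{proof}
Suppose that $A_1$ and $A_2$ both survive. We choose a field $F$ and a homomorphism $\chi\colon\Gamma\to F^\times$. If $A_3$ is infinite, let $F=\mathbb C$ and let $\chi$ be injective. If $A_3$ is finite, take a prime $\ell$ dividing its order and let $F$ be an algebraic closure of $\mathbb F_\ell(t)$. Then $F^\times$ contains a copy of $\Z$ and of every finite cyclic group of order prime to $\ell$. So we can choose $\chi$ with kernel the set of elements of $\ell$-power order. We also regard $\chi$ as a homomorphism on $G$.

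A {\em crossed homomorphism} is a function $d\colon G\to F$ satisfying
\[
d(gg')=d(g)+\chi(g)d(g').
\]
Equivalently, sending $g$ to the map $z\mapsto\chi(g)z+d(g)$ is a homomorphism to the affine group of $F$. Since $G$ is a free product, the values $d(x_j)$ may be prescribed subject only to the condition
\begin{equation}\label{norm}
\bigl(1+\chi(x_j)+\cdots+\chi(x_j)^{a_j-1}\bigr)\,d(x_j)=0
\end{equation}
for each $A_j$ of finite order $a_j$.

We check that the coefficient in \eqref{norm} vanishes whenever $j\leq 3$ and $A_j$ is finite. If $\chi(x_j)\neq1$, this follows from $\chi(x_j)^{a_j}=1$. If $\chi(x_j)=1$, the coefficient is $a_j$. For $j=3$ this is zero in $F$ by the choice of $\ell$. For $j=1,2$, the image of $x_j$ in $\Gamma$ is then a nontrivial element of $\ker\chi$. So $F$ has characteristic $\ell$, the order of this image is divisible by $\ell$, and again $a_j=0$ in $F$.

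The crossed homomorphisms therefore form a vector space over $F$ of dimension at least $3$. Those with $d(w)=0$ form a subspace of dimension at least $2$. Since $\chi(w)=1$, each member of this subspace factors through $\Gamma$. But a crossed homomorphism on a cyclic group is determined by its value on a generator, so the subspace has dimension at most $1$. This is a contradiction.
\end{proof}

The second lemma and its proof are due in substance to Howie \cite{Ho}. We include the argument because we need it without the assumption that $w_j$ generates $A_j$. Here $\Gamma$ need not be cyclic.

\begin{lemma}\label{degree}
If $w_1,w_2,w_3$ are all nontrivial, then $A_1,A_2,A_3$ all survive.
\end{lemma}

\begin{proof}
After killing the other factors we may assume that $n=3$. Represent $w$ by a word $W$, and let $e_j$ be the exponent sum of $x_j$ in $W$, so that $w_j=x_j^{e_j}$.

There is a homomorphism $\langle w_j\rangle\to\R/\pi\Z$ taking $w_j$ to the class of a number $\phi_j\in[\pi/3,\pi/2]$. Indeed, take $\phi_j=\lfloor m/2\rfloor\pi/m$ if $w_j$ has finite order $m$, and $\phi_j=\pi/2$ otherwise. Since $\R/\pi\Z$ is divisible, this homomorphism extends to $A_j$. Let $\theta_j\in\R$ represent the image of $x_j$. Then $e_j\theta_j\equiv\phi_j \pmod\pi$, and so $\theta_j\notin\pi\Z$.

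Regard $S^2$ as the set of unit imaginary quaternions. For $v=(v_1,v_2,v_3)\in(S^2)^3$ put
\[
u_j=\cos\theta_j+v_j\sin\theta_j,
\]
and let $W(v)$ be the unit quaternion obtained by substituting $u_j$ for $x_j$ in $W$. Conjugation by $u_j$ is the rotation through $2\theta_j$ about $v_j$. These rotations define a homomorphism $G\to SO(3)$ which is nontrivial on each factor, and it factors through $\Gamma$ if $W(v)=\pm1$. So it is enough to find such a $v$.

Suppose that there is none. For signs $\epsilon_j=\pm1$ we have
\[
W(\epsilon_1\qi,\epsilon_2\qi,\epsilon_3\qi)=\eta\,\exp\bigl((\epsilon_1\phi_1+\epsilon_2\phi_2+\epsilon_3\phi_3)\qi\bigr),
\]
where $\eta=\pm1$ does not depend on the $\epsilon_j$. Define a continuous map
\[
\psi\colon(S^2)^3\to S^2,\qquad \psi(v)=\eta\,\frac{\operatorname{Im}W(v)}{|\operatorname{Im}W(v)|}.
\]
It is equivariant for the diagonal action of $SO(3)$.

The sum $\phi_1+\phi_2+\phi_3$ lies in $[\pi,3\pi/2]$, and it is not $\pi$ because $W(\qi,\qi,\qi)\neq\pm1$. So its sine is negative. The sum of any two of the $\phi_j$ minus the third lies in $[\pi/6,2\pi/3]$, and so has positive sine. Consequently
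\begin{gather*}
\psi(\qi,\qi,\qi)=-\qi,\qquad \psi(-\qi,\qi,\qi)=\qi,\\
\psi(\qi,\qi,-\qi)=\qi,\qquad \psi(-\qi,\qi,-\qi)=-\qi.
\end{gather*}
Define $f_\pm\colon S^2\to S^2$ by $f_\pm(y)=\psi(y,\qi,\pm\qi)$. Moving the third coordinate along a path shows that $f_+$ and $f_-$ are homotopic. Both commute with the rotations about the $\qi$-axis. The map $f_+$ exchanges the poles $\pm\qi$, while $f_-$ fixes them.

A self-map of $S^2$ that commutes with these rotations is determined by its restriction to a half great circle joining the poles. This restriction can be any path with endpoints in $\{\pm\qi\}$, and a homotopy of the path fixing its endpoints gives a homotopy of the map. Since $S^2$ is simply connected, $f_-$ is homotopic to the identity and $f_+$ to the reflection in the equator. Their degrees are $1$ and $-1$, a contradiction.
\end{proof}

\section{Surgeries in a solid torus}

In this section we prove the upper bounds of Theorem \ref{main1}.

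Let $K$ be a knot with winding number $\omega\geq0$ in a solid torus $V$, and suppose that $X=V(K;\gamma)$ is Seifert fibered as $S(a_1,\ldots,a_n)$. The surface $S$ has one boundary component, and $\pi_1(S)$ is free of some rank $m$. Thus $S$ is a disk if $m=0$ and a M\"obius band if $m=1$. Let $h$ be a fiber on $\partial X=\partial V$, and let $k$ be the distance between $h$ and the meridian of $V$. We use the standard presentation
\begin{equation}\label{pres}
\pi_1(X)=\bigl\langle y_1,\ldots,y_m,x_1,\ldots,x_n,h \bigm| y_ihy_i^{-1}=h^{\pm1},\ [x_j,h]=1,\ x_j^{a_j}h^{b_j}=1\bigr\rangle .
\end{equation}
Let $G=\pi_1(X)/\ncl{h}$. It is the free product of $m$ infinite cyclic groups and the groups $\Z/a_j\Z$. Let $w\in G$ be represented by $K^*$, and put $\Gamma=G/\ncl{w}$.

\begin{lemma}\label{quotient}
$\Gamma\cong\Z/\gcd(\omega,k)\Z$.
\end{lemma}

\begin{proof}
Let $E$ be the exterior of $K$ in $V$. Killing the core of any Dehn filling of $E$ along $\partial N(K)$ amounts to killing the image of $\pi_1(\partial N(K))$ in $\pi_1(E)$. Hence
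\[
\pi_1(X)/\ncl{K^*}\cong\pi_1(E)/\ncl{\pi_1(\partial N(K))}\cong\pi_1(V)/\ncl{K},
\]
compatibly with the maps from $\pi_1(\partial V)$. In $\pi_1(V)=\Z$ the curves $K$ and $h$ represent $\pm\omega$ and $\pm k$.
\end{proof}

\begin{theorem}\label{solid}
Either $S$ is a disk and $n\leq3$, or $S$ is a M\"obius band and $n\leq1$. If $n=3$, then after renumbering $\gcd(a_1,a_2)=1$ and $a_3=\gcd(\omega,k)$.
\end{theorem}

\begin{proof}
The group $\Gamma$ is cyclic by Lemma \ref{quotient} and finite by Lemma \ref{finite} below. Its abelianization has rank at least $m-1$, so $m\leq1$.

If $m=1$ and $n\geq2$, then $G$ has at least three factors. By Theorem \ref{algebra}, two of them are finite and the remaining one is isomorphic to $\Gamma$. This is impossible, since one factor is infinite. If $m=0$ and $n\geq3$, then Theorem \ref{algebra} and Lemma \ref{quotient} give $n=3$ and the stated conditions on the multiplicities.
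\end{proof}

\begin{lemma}\label{finite}
$\Gamma$ is finite.
\end{lemma}

\begin{proof}
Otherwise $\omega=k=0$. Since $k=0$, the fiber $h$ is a meridian of $V$. A punctured meridian disk shows that $h$ is homologous in the exterior of $K$ to $\pm\omega$ times a meridian of $K$. So $h=0$ in $H_1(X)$.

On the other hand, by \eqref{pres} there is a homomorphism $\pi_1(X)\to\Q/\Z$ given by
\[
h\mapsto \frac12,\qquad x_j\mapsto-\frac{b_j}{2a_j},\qquad y_i\mapsto0 .
\]
So $h\neq0$ in $H_1(X)$, a contradiction.
\end{proof}

\section{Surgeries with a seiferter}

In this section we pass to knots in $S^3$. We begin with the examples that attain the bounds. The surgeries themselves are those of Kalliongis and Tsau \cite{KT}.

\begin{lemma}\label{examples}
Let $p,q,r,s\geq2$ satisfy $\gcd(p,q)=\gcd(r,s)=1$. Let $K=T_{p,q}\#T_{r,s}$ be the connected sum of the two torus knots, and let $\gamma=pq+rs$.
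\begin{itemize}
\item[(1)] $K(\gamma)=S^2(p,q,r,s)$, and the fiber $c$ of multiplicity $s$ is a seiferter.
\item[(2)] If $V$ is the exterior of $c$, then $V(K;\gamma)=D^2(p,q,r)$.
\end{itemize}
In particular, taking $s=r+1$, every triple in Theorem \ref{main1} occurs.
\end{lemma}

\begin{proof}
Form $K$ by tying $T_{p,q}$ into $T_{r,s}$ inside a small ball. The boundary of this ball meets the exterior of $K$ in a meridional annulus $B$. This annulus cuts the exterior into a copy $E_1$ of the exterior of $T_{p,q}$ and an exterior $E_2$ of $T_{r,s}$ in its standard position. Let $B_i$ be the closure of $\partial E_i-B$.

Since $\gamma$ is an integer, the surgery curve crosses each $B_i$ in one spanning arc. So the new solid torus is a product region between $B_1$ and $B_2$, and $K(\gamma)$ is obtained by gluing $E_1$ to $E_2$ along their boundaries. Complete the two arcs with a common spanning arc of $B$. We get longitudes of $E_1$ and $E_2$ which are identified by the gluing, and whose slopes add up to $\gamma$. We can choose the arc in $B$ so that these slopes are $pq$ and $rs$.

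These are the fiber slopes of $E_1=D^2(p,q)$ and $E_2=D^2(r,s)$, so the two fibrations fit together. The exceptional fibers of $E_2$ are the cores of the solid tori of a genus one Heegaard splitting of $S^3$, so they are unknotted. This proves (1). Removing a fibered neighborhood of $c$ gives (2).
\end{proof}

\begin{theorem}\label{seif}
Suppose that a Seifert fibration of $K(\gamma)$ has a fiber $c$, of multiplicity $s\geq1$, which is a seiferter. Then the fibration is over $S^2$ with at most four exceptional fibers or over $P^2$ with at most two.

If there are four, then $c$ is one of them. The other multiplicities can be labeled $p,q,r$ so that $\gcd(p,q)=\gcd(r,s)=1$ and $r$ divides the linking number of $K$ and $c$.
\end{theorem}

\begin{proof}
Let $N(c)$ be a small fibered neighborhood of $c$. The closure of its complement in $S^3$ is a solid torus $V$. The winding number $\omega$ of $K$ in $V$ is, up to sign, the linking number of $K$ and $c$. The fibration restricts to $V(K;\gamma)$, so Theorem \ref{solid} applies. Restoring $N(c)$ caps off the base with a disk and adds at most one exceptional fiber. This proves the first assertion.

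If there are four exceptional fibers, then $s\geq2$ and $V(K;\gamma)=D^2(p,q,r)$, with $\gcd(p,q)=1$ and $r=\gcd(\omega,k)$. Let $\mu,\lambda$ be the meridian and preferred longitude of $c$, and let $h$ be a fiber on $\partial V$. The meridian of $V$ is $\lambda$, so $k=\Delta(h,\lambda)$, while $s=\Delta(h,\mu)$. Since $h$ is a primitive class, $\gcd(k,s)=1$. As $r$ divides $k$, we get $\gcd(r,s)=1$.
\end{proof}

\textbf{Remark.} If the seiferter is a regular fiber, or has linking number $\pm1$ with $K$, then Theorem \ref{seif} allows only three exceptional fibers. This is the bound expected for hyperbolic knots.

\section{Surgeries on non-hyperbolic knots}

In this section we remove the hypothesis on seiferters for torus knots and satellite knots. The division into cases follows Miyazaki and Motegi \cite{MM1}. We need the following known facts.

\begin{lemma}\label{known}
\mbox{}
\begin{itemize}
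\item[(1)] {\rm(Moser \cite{Mo})} A surgery on a torus knot or the trivial knot is reducible or has a Seifert fibration over $S^2$ with at most three exceptional fibers.
\item[(2)] {\rm(Gabai \cite{Ga}, Scharlemann \cite{Sch})} Let $K$ be a knot in a solid torus $V$ which lies in no $3$-ball in $V$, and let $\gamma$ be a non-meridional slope. Then $V(K;\gamma)$ has a lens space summand, or has incompressible boundary, or is a solid torus. In the last case $K$ is a closed braid in $V$.
\item[(3)] {\rm(Gordon \cite[Lemma 3.3]{Go1})} Let $V\subset S^3$ be a solid torus with core $J$, and let $K\subset V$ have winding number $\omega\neq0$. Let $a/b$ be in lowest terms. If $V(K;a/b)$ is a solid torus, then $\gcd(a,\omega)=1$ and $K(a/b)=J(a/(b\omega^2))$.
\item[(4)] {\rm(Gordon and Luecke \cite{GL})} If $J$ is a hyperbolic knot in $S^3$, $a/b$ is in lowest terms, and $J(a/b)$ contains an incompressible torus, then $|b|\leq2$.
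\end{itemize}
\end{lemma}

\begin{theorem}\label{nonhyp}
Let $K$ be a non-hyperbolic knot in $S^3$. Any Seifert fibration of $K(\gamma)$ is over $S^2$ with at most four exceptional fibers or over $P^2$ with at most two. If there are four, their multiplicities form two coprime pairs.
\end{theorem}

\begin{proof}
The group $H_1(K(\gamma))$ is cyclic and surjects onto the first homology of the base surface. So the base is $S^2$ or $P^2$. There is nothing to prove if the base is $S^2$ with at most three exceptional fibers, or $P^2$ with at most two. In the remaining cases some fiber is a seiferter by Lemma \ref{findseif} below, and Theorem \ref{seif} gives the result.
\end{proof}

\begin{lemma}\label{findseif}
Let $K$ be non-hyperbolic. If $Y=K(\gamma)$ is Seifert fibered over $S^2$ with at least four exceptional fibers, or over $P^2$ with at least three, then after an isotopy of the fibration some fiber is a seiferter.
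\end{lemma}

\begin{proof}
The base orbifold is not $S^2(2,2,2,2)$, whose group surjects onto $(\Z/2\Z)^2$. So it has negative Euler characteristic. It follows that $Y$ is irreducible, that $\pi_1(Y)$ is infinite, that the Seifert fibration of $Y$ is unique, and that every incompressible torus in $Y$ is isotopic to a union of fibers. See \cite[Sections 1.2 and 2.1]{Ha}. Also, a curve in the base which encloses exactly two cone points gives an incompressible torus. By Lemma \ref{known}(1), $Y$ is not a surgery on a torus knot or the trivial knot.

Hence $K$ is a satellite knot. Choose a companion solid torus $V$ whose core $J$ has atoroidal exterior $E(J)$. Then $J$ is a nontrivial torus knot or a hyperbolic knot, and $K$ is neither a core of $V$ nor contained in a $3$-ball in $V$. Since $Y$ has no lens space summand, Lemma \ref{known}(2) leaves two cases.

\textit{Case 1: $V(K;\gamma)$ is a solid torus.} Then $K$ is a closed braid in $V$ other than the core, so $\omega\geq2$. By Lemma \ref{known}(3), $Y$ is a surgery on $J$ whose slope has denominator at least $4$. We have seen that $J$ cannot then be a torus knot. By Lemma \ref{known}(4) it cannot be hyperbolic either. So this case does not occur.

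\textit{Case 2: $V(K;\gamma)$ has incompressible boundary.} Then $\partial V$ is incompressible in $Y$, and we may isotope the fibration so that $\partial V$ is a union of fibers. Now $E(J)$ is Seifert fibered, so $J$ is a torus knot. The fibration of a nontrivial torus knot exterior is unique up to isotopy, and its exceptional fibers are unknotted in $S^3$. They are disjoint from $K$, so each of them is a seiferter.
\end{proof}

\section{Surgeries in a lens space}

In this section we apply Theorem \ref{algebra} to reducible surgeries. For a knot in $S^3$, Howie's theorem \cite{Ho} allows at most two summands with nontrivial first homology. Reducible surgeries on knots in lens spaces are the subject of a cabling conjecture of Baker \cite{Ba}. There the sharp bound is three.

\begin{theorem}\label{lens}
Let $K$ be a knot in a closed orientable $3$-manifold $M$ with cyclic fundamental group. Suppose that $M(K;\gamma)=Y_1\#\cdots\#Y_n$, where $H_1(Y_j)\neq0$ for all $j$. Then $n\leq3$, and $n\leq2$ if $K$ generates $H_1(M)$.

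If $n=3$ and the $Y_j$ are lens spaces, then two of them have fundamental groups of coprime orders, and the fundamental group of the third is $H_1(M)/\langle[K]\rangle$.
\end{theorem}

\begin{proof}
Assume that $n\geq3$. As in Lemma \ref{quotient},
\[
\pi_1(M(K;\gamma))/\ncl{K^*}\cong H_1(M)/\langle[K]\rangle ,
\]
which is cyclic. Choose a nontrivial cyclic quotient $A_j$ of each $\pi_1(Y_j)$, and let $w$ be the image of $K^*$ in $G=A_1*\cdots*A_n$. Then $\Gamma=G/\ncl{w}$ is a quotient of $H_1(M)/\langle[K]\rangle$. By Theorem \ref{algebra}, $n=3$ and $\Gamma$ is nontrivial, so $K$ does not generate $H_1(M)$.

If the $Y_j$ are lens spaces, take $A_j=\pi_1(Y_j)$. Then $\Gamma\cong H_1(M)/\langle[K]\rangle$, and the last assertion is the second part of Theorem \ref{algebra}.
\end{proof}

\textbf{Remark.} Three summands are obtained by $pq$-surgery on a torus knot $T_{p,q}$ lying in a $3$-ball in a lens space.

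\end{document}
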